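\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Moments of theta series and Albanese maps]{Moments of theta series and Albanese maps of ball quotients}
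\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that any $k$ linearly independent holomorphic one-forms on a compact congruence ball quotient of the simplest type and of large dimension $n$ have generic rank $\min(k,n)$, provided that $|k-n|\ge n^{3/4}$. There is no condition on the level or on the CM field. The proof rests on a Gaussian formula for the moments of unitary theta series, with an error term that is uniform in all the data.
\end{abstract}
\maketitle

\section*{Introduction}

The maps from a compact K\"ahler manifold to tori and to irregular varieties are governed by the wedge products of its holomorphic one-forms. By the theorem of Castelnuovo and de Franchis and its extension by Catanese \cite{Ca}, linearly independent forms with vanishing product come with a fibration. This article studies when such products vanish on arithmetic quotients of the complex ball.

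Let $F$ be a totally real field of degree $d\ge2$ and $E$ a CM extension of $F$. Let $V$ be a Hermitian space over $E$ which has signature $(n,1)$ at one real place and is definite at the others. By a \emph{congruence ball quotient} we mean a compact manifold $X=\Gamma\backslash\mathbb{B}^n$, where $\Gamma\subset\PU(n,1)$ is a torsion-free lattice containing the image of a congruence subgroup of $\SU(V)$. These are the cocompact congruence lattices of the simplest type.

Kazhdan \cite{Ka} constructed holomorphic one-forms on suitable such $X$ from theta series. By work of Bergeron, Millson and M\oe glin \cite{BMM} and of Liu \cite{Liu}, all holomorphic one-forms arise in this way. Clozel \cite{Cl} and Venkataramana \cite{Ve} obtained non-zero cup products after replacing the factors by suitable Hecke translates. Eyssidieux \cite{Ey} showed that the Albanese map becomes an immersion on some finite cover, a fact used by Llosa Isenrich and Py \cite{LP} to construct subgroups of hyperbolic groups. These results change the forms or the level in an uncontrolled way. They leave open whether \emph{given} forms have non-zero product, and what the Albanese dimension of a \emph{given} $X$ is. The problem has content, since some ball quotients of dimensions $2$ and $3$ fibre over curves of genus at least two \cite{Liv,De}.

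Our main theorem answers both questions in large dimension, outside a window of relative size $n^{-1/4}$.

\begin{thm}[Thm.~\ref{thm:rank} and Cor.~\ref{cor:alb}]\label{thm:intro1}
There is an absolute constant $n_0$ with the following property. Let $X$ be a congruence ball quotient of dimension $n\ge n_0$ and let $\eta_1,\dots,\eta_k$ be linearly independent holomorphic one-forms on $X$.
\begin{enumerate}
\item If $k\le n-n^{3/4}$, then $\eta_1\wedge\dots\wedge\eta_k\ne0$.
\item If $k\ge n+n^{3/4}$, then the $\eta_i$ span the cotangent space at a general point.
\end{enumerate}
In particular, if $q=h^{1,0}(X)$ satisfies $|q-n|\ge n^{3/4}$, then the Albanese image of $X$ has dimension $\min(q,n)$.
\end{thm}

Part (1) is false for $k>n$ and part (2) is false for $k<n$, so both ranges are asymptotically optimal. We deduce them from a statement on the distribution of values. Give $X$ its invariant probability measure. For orthonormal $\eta_1,\dots,\eta_k$, let $\cG(x)=(\langle\eta_i,\eta_j\rangle_x)$ be the matrix of pointwise inner products. Let $Z$ be a $k\times n$ matrix of independent centred complex Gaussians of variance $1/n$ and put $\cW=ZZ^*$.

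\begin{thm}[Cor.~\ref{cor:gram}]\label{thm:intro2}
Let $n\ge n_0$ and $1\le p\le n^{3/10}$. For every monomial $P$ of degree $p$ in the entries of a $k\times k$ matrix,
\[
\Bigl|\int_XP(\cG(x))\,dx-\EE\,P(\cW)\Bigr|\le e^{-dn/(200p)}.
\]
\end{thm}

This is a statement of random wave type; see \cite{ABL} for that heuristic in the level aspect. For theta lifts to $\GL_2$, Humphries and Khan \cite{HK} proved that dihedral Maass forms of large eigenvalue have Gaussian fourth moment. In Theorem~\ref{thm:intro2} the $\eta_i$ need not be Hecke eigenforms. This matters, because forms pulled back by a fibration have no reason to be eigenforms.

We now describe the method. The Siegel--Weil formula expresses a moment of theta series as a value of a Siegel Eisenstein series, which here is a sum over rational unitary matrices. We break the sum into orbits of a torus. The monomial matrices give the Gaussian moment. Every other orbit unfolds to an adelic integral of Brascamp--Lieb type \cite{BL}, which we bound by a large negative power of a height. The difficulty is that the torus is non-compact at split places, and that the Schwartz functions may be ramified at arbitrarily many of these without being factorisable. We cannot lose even a constant at each place. We avoid such losses by combining rearrangements with an entropy estimate.

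We do not settle the range $|k-n|<n^{3/4}$, and we have not computed $n_0$. The result on theta series (Thm.~\ref{thm:wick}) makes no use of the trace formula. Its application to arbitrary one-forms depends on Thm.~\ref{thm:surj}, whose published proofs use the endoscopic classification for unitary groups.

The article is arranged as follows. Sec.~\ref{sec:notation} fixes notation for theta series and heights. Sec.~\ref{sec:known} collects what we need from the theory of theta lifts. In Sec.~\ref{sec:main} we decompose the moments and derive the main results from a bound on the connected pieces. Sec.~\ref{sec:orbits} reduces this bound to a multilinear inequality, which is proved in Sec.~\ref{sec:bounds}.

\section{Notation and Preliminaries}\label{sec:notation}

Put $m=n+1$ and $r=\lfloor(n-1)/2\rfloor$. We always assume that $n$ exceeds a large absolute constant and that $1\le p\le n^{3/10}$. Thus $p^3\log n=o(r)$. The letter $C$ denotes absolute constants, which may change from line to line.

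Let $\tau_1$ be the real place where $V$ is indefinite and put $G=\SU(V)$. Let $\A$ be the adele ring of $F$. The compact spaces $[G]=G(F)\backslash G(\A)$ and $[\U(V)]$ carry probability measures. Let $E^1$ be the group of elements of $E$ of norm one. The number $N$ of roots of unity in $E$ is at most $8d^2$, since $\sqrt{N/2}\le\varphi(N)\le2d$.

\subsection{Theta series}

Fix a non-trivial character $\psi$ of $F\backslash\A$, a traceless $\iota\in E^\times$, and a unitary Hecke character $\chi$ of $E$ which restricts to the quadratic character of $E/F$. For $\alpha\in F^\times$ let $W_\alpha$ be the line $E$ with skew-Hermitian form $\iota\alpha x\bar y$. These data define a Weil representation of $\U(V)(\A)$ on a Schwartz space $\cS_\alpha$ attached to $V\otimes W_\alpha$. We give $\cS_\alpha$ the $L^2$ inner product for the Tamagawa measure. Each $\phi\in\cS_\alpha$ has a theta series $\theta_\alpha(\phi)$ on $[\U(V)]$.

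At a real place $\tau\ne\tau_1$ the $\SU(V_\tau)$-invariants form a line, spanned by the vacuum vector, which we take of norm one. Let $\cS_\alpha^\circ$ be the space of $\phi$ whose component at each such $\tau$ is the vacuum. At $\tau_1$ the Weil representation is a sum of infinite-dimensional lowest weight modules or of infinite-dimensional highest weight modules, according to the sign of $\tau_1(\alpha)$. We choose $\iota$ so that the module generated by a holomorphic one-form is of the kind that occurs for $\tau_1(\alpha)>0$.

Let $\cA$ be a set of representatives for $\{\alpha\in F^\times:\tau_1(\alpha)>0\}/\Nm E^\times$. The signs at the other real places are unrestricted. Put
\[
\cT=\operatorname{span}\{\theta_\alpha(\phi)|_{[G]}:\alpha\in\cA,\ \phi\in\cS_\alpha^\circ\}\subset L^2([G]).
\]

\subsection{Isometries and their action}\label{sec:action}

Let $A=\{1,\dots,p\}$, $B=\{p+1,\dots,2p\}$ and $I=A\cup B$. For $\alpha\in\cA^I$, let $W_A$ and $W_B$ be the orthogonal sums of the lines $W_{\alpha_i}$ over $A$ and over $B$. Let $\Isom(\alpha)$ be the set of isometries $\gamma=(\gamma_{ba})\colon W_A\to W_B$. We call a matrix \emph{unitary} if it lies in some $\Isom(\alpha)$.

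An isometry induces a canonical unitary operator
\[
\omega(\gamma)\colon\widehat{\bigotimes}_{a\in A}\cS_{\alpha_a}\longrightarrow\widehat{\bigotimes}_{b\in B}\cS_{\alpha_b}.
\]
It is characterised by intertwining the actions of the Heisenberg groups and preserving the theta distribution. Hence it is compatible with composition, with orthogonal sums and with permutation of the lines. It is a tensor product of local unitary operators $\omega_v(\gamma)$, for which we use two standard formulas.

At a real place $\tau\ne\tau_1$, write $\gamma$ in bases of vectors of length $\pm1$ in the given lines. Let $\gamma^+$ be the block between the positive parts. The matrix coefficient of $\omega_\tau(\gamma)$ between the vacuum vectors has absolute value
\begin{equation}\label{eq:vacuum}
|\det\gamma^+|^{-m}.
\end{equation}
If $s_j$ are the Cartan parameters of $\gamma$, then $|\det\gamma^+|=\prod_j\cosh s_j$. In particular, every entry of $\gamma$ in these bases has absolute value at most $|\det\gamma^+|$.

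At a finite place $v$, the space $V_v$ is the sum of $r$ hyperbolic planes and a space $V_{0}$. In the mixed model \cite[Ch.~2]{MVW}, the local Weil representation for a line $W$ consists of locally constant compactly supported functions on $E_v^r$, with values in the Weil representation for $V_0\otimes W$. We use the same Haar measure on $E_v^r$ for all lines. Then
\begin{equation}\label{eq:mixed}
(\omega_v(\gamma)\Phi)(\gamma x)=|\det\gamma|_{E_v}^{-r/2}\,\omega_{0}(\gamma)\Phi(x),\qquad x\in(E_v^r)^p,
\end{equation}
with $\omega_0(\gamma)$ unitary. This includes the split places.

\subsection{Heights}

For a place $w$ of $E$, let $|\ |_w$ be the normalised absolute value, so that $|z|_w=z\bar z$ at a complex place. For finite $w$, let $q_w$ be the size of the residue field. Put $h(z)=\prod_w\max(1,|z|_w)$.

The first part of the next lemma is a weak form of a theorem of Schinzel \cite{Sc}, proved in the manner of \cite{HS}. For the second part compare \cite{LM}.

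\begin{lemma}\label{lem:height}\leavevmode
\begin{enumerate}
\item If $t\in F\setminus\{0,\pm1\}$, then $h(t)\ge2^{d/2}$.
\item For $R\ge1$, at most $C^dR^2$ elements $z\in E$ satisfy $h(z)\le R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ratio $|t(1-t^2)|_w/\max(1,|t|_w)^4$ is at most $1$ at finite places. It is at most $1/4$ at the $d$ complex places, since $t$ is real there. The product formula gives $h(t)^4\ge4^d$.

For (2), let $z\ne z'$ have height at most $R$. The ratios
\[
\frac{|z-z'|_w}{\max(1,|z|_w)\max(1,|z'|_w)}
\]
have product at least $R^{-2}$ and are at most $1$ at finite places. So at some complex place, $z$ and $z'$ have chordal distance at least $R^{-1/d}$ on the Riemann sphere. The sphere is a union of $CR^{2/d}$ sets of smaller diameter, and the pigeonhole principle concludes.
\end{proof}

Let $\gamma\in\Isom(\alpha)$. Its \emph{graph} has vertex set $I$, with an edge between $a\in A$ and $b\in B$ when $\gamma_{ba}\ne0$. We call $\gamma$ \emph{connected} if its graph is. Give the two orientations of an edge the weights $g_{ab}=\gamma_{ba}$ and $g_{ba}=(\gamma^{-1})_{ab}$. Unitarity says that $g_{ji}=(\alpha_j/\alpha_i)\bar g_{ij}$. Hence
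\begin{equation}\label{eq:t}
t_{ij}:=g_{ij}g_{ji}=(\alpha_j/\alpha_i)\Nm g_{ij}\in F^\times,\qquad\sum_jt_{ij}=1,
\end{equation}
where $j$ runs over the neighbours of $i$.

A \emph{cycle weight} is the product $c$ of the $g_{ij}$ along a closed oriented path of length at most $2p$. Each $t_{ij}$ is a cycle weight, and $c\bar c$ is the product of the $t_{ij}$ along the path. Define
\[
H_w=H_w(\gamma)=\max\bigl(1,\max_c|c|_w\bigr),\qquad H=H(\gamma)=\prod_wH_w.
\]
Two matrices are in the same \emph{class} if they differ by invertible diagonal matrices on the left and on the right. The graph, the cycle weights and $H$ depend only on the class.

At $\tau_1$ all the $t_{ij}$ lie in $(0,1]$. If $\gamma$ is connected and $p\ge2$, then some vertex has two neighbours, so some $t_{ij}$ lies in $(0,1)$. By Lemma~\ref{lem:height},
\begin{equation}\label{eq:gap}
H(\gamma)\ge2^{d/2}\ge2.
\end{equation}

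\section{Some results on theta lifts from unitary groups}\label{sec:known}

We first recall that the lifts from lines account for all holomorphic one-forms.

\begin{thm}[{\cite[\S7]{BMM}, \cite[Prop.~4.13 and its proof]{Liu}}]\label{thm:surj}
Let $\pi$ be an irreducible space of automorphic forms on $[\U(V)]$ which contributes to $H^{1,0}$ of the associated Shimura varieties. Then, up to twisting by a character of the determinant, $\pi$ is contained in the theta lift of an automorphic character of $\U(W)$ for some skew-Hermitian line $W$.
\end{thm}

By strong approximation, the components $\eta^{(1)},\dots,\eta^{(n)}$ of a $(1,0)$-form $\eta$ on $X$ in a unitary frame are functions on $[G]$.

\begin{cor}\label{cor:surj}
If $\eta$ is holomorphic, then its components lie in $\cT$.
\end{cor}

\begin{proof}
After passing to a congruence cover, $X$ is a component of a Shimura variety for $\U(V)$. Extend $\eta$ by zero and apply Thm.~\ref{thm:surj} to each of its finitely many constituents. The twists are trivial on $G$. By the choice of $\iota$, each line that occurs is isometric to some $W_\alpha$ with $\alpha\in\cA$. Averaging over $\SU(V_\tau)$ for $\tau\ne\tau_1$ puts the Schwartz function in $\cS_\alpha^\circ$. We may also project it to an eigenspace of the compact group $\U(W_\alpha)(F_\infty)$. The integral defining the lift is then a finite linear combination of theta series.
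\end{proof}

Next we put the Siegel--Weil formula in the form that we need. The integral is over $G$ rather than $\U(V)$, and $W_A$ and $W_B$ are not assumed to be isometric.

\begin{prop}\label{prop:SW}
Let $\alpha\in\cA^I$ and $\phi_i\in\cS^\circ_{\alpha_i}$. Put $\Phi_A=\bigotimes_{a\in A}\phi_a$ and $\Phi_B=\bigotimes_{b\in B}\phi_b$. Then
\[
\int_{[G]}\prod_{a\in A}\theta_{\alpha_a}(\phi_a)\prod_{b\in B}\overline{\theta_{\alpha_b}(\phi_b)}\,dg=\sum_{\gamma\in\Isom(\alpha)}\langle\omega(\gamma)\Phi_A,\Phi_B\rangle,
\]
and the series converges absolutely.
\end{prop}

\begin{proof}
The integrand is the restriction of a theta series $\Theta$ on $[\U(V)]$, attached to $W'=W_A\oplus(-W_B)$ and the trivial splitting character. Fourier inversion on $[\U(1)]$ shows that the integral equals $\sum_\xi I_\xi$, where $\xi$ runs over the characters of $[\U(1)]$ and
\[
I_\xi=\int_{[\U(V)]}\Theta(g)\,\overline{\xi(\det g)}\,dg.
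\]

Suppose that $I_\xi\ne0$. At a split place $v$, the character $\xi_v\circ\det$ then occurs in the theta correspondence for $(\GL_m,\GL_{2p})$. By \cite[Th\'eor\`eme~1]{Mi}, every representation of $\GL_m$ which occurs is a subquotient of a normalised induced representation $1_{\GL_{m-2p}}\times\pi'$. Since $\xi_v$ is unitary, comparing supercuspidal supports gives $\xi_v=1$. Thus the Hecke character $z\mapsto\xi(z/\bar z)$ of $E$ is trivial at a set of places of density one, and $\xi=1$. So the integral equals $I_1$.

Suppose that $W_A$ and $W_B$ are isometric. As $m>2p$, we are in the convergent range of the Siegel--Weil formula \cite[Th\'eor\`eme~5]{We}; see also \cite{Ic}. It equates $I_1$ with an absolutely convergent Eisenstein series, indexed by the maximal isotropic subspaces of $W'$. Since $W_A$ is anisotropic, these are the graphs of the isometries $\gamma$. The term indexed by $\gamma$ is $\langle\omega(\gamma)\Phi_A,\Phi_B\rangle$, as in the Rallis inner product formula \cite[\S2]{Li}.

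Otherwise $W_A$ and $W_B$ are non-isometric at some place $v\ne\tau_1$, and we must show that $I_1=0$. If $v$ is real, let $s_A\ne s_B$ be the numbers of positive lines. Then $\Theta$ transforms under $\U(V_v)$ by the non-trivial character $\det^{\pm(s_A-s_B)}$, so $I_1=0$. If $v$ is finite, then $W'_v$ lies in the non-split Witt tower of even dimension. By the conservation relation \cite[Thm.~1.10]{SZ}, the dimensions at which the trivial representation of $\U(V_v)$ first occurs in the two even towers have sum $2m+2$. In the split tower this dimension is $0$. As $2p<2m+2$, the trivial representation does not occur for $W'_v$, and again $I_1=0$.
\end{proof}

Taking $p=1$, we see that theta series for different $\alpha\in\cA$ are orthogonal on $[G]$, and that
\begin{equation}\label{eq:norm}
\|\theta_\alpha(\phi)\|^2=\sum_{u\in E^1}\langle\omega(u)\phi,\phi\rangle.
\end{equation}

\section{Moment Integrals and Main Results}\label{sec:main}

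Let $\theta_i\in\cT$ for $i\in I$, and write $\theta_i=\sum_{\alpha\in\cA}\theta_\alpha(\phi_{i,\alpha})$ as a finite orthogonal sum. By Prop.~\ref{prop:SW},
\begin{equation}\label{eq:moment}
\int_{[G]}\prod_{a\in A}\theta_a\prod_{b\in B}\bar\theta_b\,dg=\sum_{\alpha\in\cA^I}\ \sum_{\gamma\in\Isom(\alpha)}\Bigl\langle\omega(\gamma)\bigotimes_{a}\phi_{a,\alpha_a},\bigotimes_{b}\phi_{b,\alpha_b}\Bigr\rangle.
\end{equation}

Call $J\subset I$ \emph{balanced} if $|J\cap A|=|J\cap B|$. Since $\gamma$ is invertible, the components of its graph are balanced. For balanced $J$, form the right side of \eqref{eq:moment} for the family $(\theta_i)_{i\in J}$, and let $\kappa(J)$ be the contribution of the connected $\gamma$. As $\omega(\gamma)$ is compatible with orthogonal sums, \eqref{eq:moment} equals
\begin{equation}\label{eq:pieces}
\sum_{\mathcal P}\prod_{J\in\mathcal P}\kappa(J),
\end{equation}
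where $\mathcal P$ runs over the partitions of $I$ into balanced sets. We have $\kappa(\{a,b\})=(\theta_a,\theta_b)$, the inner product in $L^2([G])$. The larger pieces are controlled by the next proposition, whose proof occupies Sections~\ref{sec:orbits} and~\ref{sec:bounds}.

\begin{prop}\label{prop:connected}
If $p\ge2$, then $|\kappa(I)|\le2^{-dr/(40p)}\prod_{i\in I}\|\theta_i\|$.
\end{prop}

\begin{thm}\label{thm:wick}
For all $\theta_1,\dots,\theta_{2p}\in\cT$,
\[
\Bigl|\int_{[G]}\prod_{a\in A}\theta_a\prod_{b\in B}\bar\theta_b\,dg-\sum_{\pi}\prod_{a\in A}(\theta_a,\theta_{\pi(a)})\Bigr|\le e^{-dn/(200p)}\prod_{i\in I}\|\theta_i\|,
\]
where $\pi$ runs over the bijections $A\to B$.
\end{thm}

\begin{proof}
The partitions into pairs in \eqref{eq:pieces} give the main term. There are at most $(2p)^{2p}$ other partitions. By Prop.~\ref{prop:connected}, applied to the parts with more than two elements, each contributes at most $2^{-dr/(40p)}\prod\|\theta_i\|$. Finally $(2p)^{2p}2^{-dr/(40p)}\le e^{-dn/(200p)}$ for large $n$.
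\end{proof}

We return to orthonormal holomorphic one-forms $\eta_1,\dots,\eta_k$ and to the matrices $\cG(x)$ and $\cW=ZZ^*$ of the introduction.

\begin{cor}\label{cor:gram}
For every monomial $P$ of degree $p$ in the matrix entries,
\[
\Bigl|\int_XP(\cG(x))\,dx-\EE\,P(\cW)\Bigr|\le e^{-dn/(200p)}.
\]
\end{cor}

\begin{proof}
On $[G]$ we have $\cG=\Omega\Omega^*$, where $\Omega=(\eta_i^{(s)})$ is a $k\times n$ matrix. Its entries lie in $\cT$ by Cor.~\ref{cor:surj}. The isotropy group acts irreducibly on the cotangent space, so Schur orthogonality shows that the entries are orthogonal, each of norm $n^{-1/2}$. Now $P(\cG)$ is a sum of $n^p$ products of $p$ entries and $p$ conjugate entries. Apply Thm.~\ref{thm:wick} to each product. By Wick's formula the main term is the corresponding moment of $Z$, and the error is at most $n^{-p}e^{-dn/(200p)}$.
\end{proof}

A maximal minor of $\cG$ may have degree far beyond the range of Cor.~\ref{cor:gram}. We therefore detect a zero eigenvalue with a Chebyshev polynomial.

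\begin{thm}\label{thm:rank}
Let $\eta_1,\dots,\eta_k$ be linearly independent holomorphic one-forms on $X$, with $|k-n|\ge n^{3/4}$. At a general point they span a space of dimension $\min(k,n)$.
\end{thm}

\begin{proof}
We may assume that the forms are orthonormal and, after discarding some, that $k\le2n$. Put $l=\min(k,n)$, $L=\max(k,n)$ and $a=L-l\ge n^{3/4}$. Both $\cG(x)$ and $\cW$ have rank at most $l$. Denote their $l$ largest eigenvalues by $\lambda_1\ge\dots\ge\lambda_l$. Since the forms are holomorphic, it suffices to find one $x$ with $\lambda_l(\cG(x))\ne0$.

We first recall two tail bounds for $\cW$; compare \cite{CD}. The unordered non-zero eigenvalues of $n\cW$ have density
\[
c_{l,a}^{-1}\prod_iy_i^ae^{-y_i}\prod_{i<j}(y_i-y_j)^2,\qquad c_{l,a}=\prod_{j=1}^lj!\,(a+j-1)!.
\]
If $y_i$ is the smallest, then $(y_i-y_j)^2\le y_j^2$. Hence
\[
\Pr(n\lambda_l\le y)\le\frac{l\,c_{l-1,a+2}}{c_{l,a}}\cdot\frac{y^{a+1}}{a+1}=\frac{L!}{(l-1)!}\cdot\frac{y^{a+1}}{((a+1)!)^2}\le\Bigl(\frac{e^2Ly}{(a+1)^2}\Bigr)^{a+1}.
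\]
With $y_-=n^{-1/2}/50$ this gives $\Pr(\lambda_l\le y_-)\le2^{-a}$.

Next, the unit spheres of $\CC^k$ and $\CC^n$ have $\frac14$-nets of sizes at most $9^{2k}$ and $9^{2n}$, and $\|Z\|\le2\max|u^*Zv|$ over these nets. So $\Pr(\lambda_1\ge y)\le9^{6n}e^{-ny/4}$. This is at most $e^{-ny/8}$ for $y\ge y_+:=110$.

Take $p=\lfloor n^{3/10}\rfloor$ and $s=\lfloor p/2\rfloor$. Let $T_s$ be the Chebyshev polynomial of degree $s$ and put
\[
Q(y)=T_s\Bigl(\frac{y_++y_--2y}{y_+-y_-}\Bigr)^2=\sum_{j=0}^pb_jy^j.
\]
Then $Q\ge0$ on the real line, $Q\le1$ on $[y_-,y_+]$, and $\sum|b_j|\le C^p$. Since $T_s(\cosh t)=\cosh(st)$ and $s\sqrt{y_-}\ge n^{1/20}/C$, we also have $Q(0)\ge n^2$. The two tail bounds give
\[
\EE\sum_{i\le l}Q(\lambda_i(\cW))\le l+lC^p(2^{-a}+e^{-n})\le2n.
\]

For a positive semidefinite matrix $M$ of rank at most $l$,
\[
\sum_{i\le l}Q(\lambda_i(M))=lb_0+\sum_{j=1}^pb_j\tr M^j,
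\]
and $\tr M^j$ is a sum of $k^j$ monomials. By Cor.~\ref{cor:gram},
\[
\int_X\sum_{i\le l}Q(\lambda_i(\cG(x)))\,dx\le2n+C^p(2n)^pe^{-n^{7/10}/100}\le3n.
\]
If $\lambda_l(\cG(x))$ vanished for all $x$, the integral would be at least $Q(0)\ge n^2$. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:alb}\leavevmode
\begin{enumerate}
\item Let $f$ be a holomorphic map from $X$ to a compact complex torus of dimension $k$, whose image lies in no translate of a proper subtorus. If $k\le n-n^{3/4}$, then $f$ is surjective. If $k\ge n+n^{3/4}$, then $f$ is generically finite onto its image.
\item If there is a dominant rational map from $X$ to a smooth projective variety $X'$ with $h^{1,0}(X')>\dim X'$, then $\dim X'>n-n^{3/4}-1$.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), a basis of the invariant one-forms pulls back to $k$ independent forms, whose generic rank is $\dim f(X)$. In (2), we pull back $\dim X'+1$ independent forms, whose product is zero. Apply Thm.~\ref{thm:rank} in both cases.
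\end{proof}

\section{Computation of the Orbit Sums}\label{sec:orbits}

In this section we prove Prop.~\ref{prop:connected}, assuming the inequality of Sec.~\ref{sec:bounds}. From now on $p\ge2$ and $\gamma\in\Isom(\alpha)$ is connected.

\subsection{The multilinear integral}

Let $S$ be a finite set of finite places of $E$, stable under conjugation. Let $U$ be the group of $S$-units in $E^1$. Put $Y_w=E_w^r$ and $Y=\prod_{w\in S}Y_w$. The action of $U$ on $Y$ preserves Haar measure.

Whenever $U$ acts on a measure space, a \emph{cut-off} is a measurable function $e\ge0$ with $\sum_{u\in U}e(uz)=1$ almost everywhere. We define the integral of a $U$-invariant density over the quotient to be its integral against a cut-off. It does not depend on the choice. A cut-off exists on $Y$ and on $Y^p$, because an element of $U$ with trivial valuations is a root of unity.

For $x=(x_a)\in Y^p$, put
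\[
L_ax=x_a\quad(a\in A),\qquad L_bx=\sum_a\gamma_{ba}x_a\quad(b\in B).
\]
Let $d\mu_w=|\det\gamma|_w^{r/2}dx$ on $Y_w^p$ and $\mu=\prod_{w\in S}\mu_w$. For $U$-invariant measurable functions $f_i\ge0$ on $Y$, set
\[
\Lambda(f)=\int_{U\backslash Y^p}\prod_{i\in I}f_i(L_ix)\,d\mu(x),\qquad\|f_i\|^2=\int_{U\backslash Y}f_i^2.
\]

\begin{prop}\label{prop:BL}
We have
\[
\Lambda(f)\le H^{Cp^2\log n}\prod_{w\in S}H_w^{-r/(8p)}\prod_{i\in I}\|f_i\|.
\]
\end{prop}

The essential point is that the first factor is independent of $S$.

\subsection{The sum over one orbit}

Let $T=(E^1)^p$, viewed as a group of diagonal matrices.

\begin{prop}\label{prop:orbit}
With the notation of Prop.~\ref{prop:SW},
\[
\Bigl|\sum_{\gamma'\in T\gamma T}\langle\omega(\gamma')\Phi_A,\Phi_B\rangle\Bigr|\le H^{-r/(10p)}\prod_{i\in I}\|\theta_{\alpha_i}(\phi_i)\|.
\]
\end{prop}

\begin{proof}
Take $S$ so large that, at every finite place outside $S$, we have $H_w=1$, each $\phi_i$ has the standard unit vector as its component, and $\gamma$ and $U$ respect the lines spanned by the standard vectors.

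Use the mixed model at the places below $S$. Then $\phi_i$ is a locally constant compactly supported function from $Y$ to a Hilbert space $\cH_i$. Here $\cH_i$ is the tensor product of the factor at $\tau_1$, the factors for $V_0$ at the places below $S$, and the lines of the vacuum and standard vectors at the other places. By \eqref{eq:mixed} there is a unitary representation $\rho_i$ of $U$ on $\cH_i$ with $(\omega(u)\phi_i)(ux)=\rho_i(u)\phi_i(x)$. Also
\begin{equation}\label{eq:coefficient}
\langle\omega(\gamma)\Phi_A,\Phi_B\rangle=\int_{Y^p}\Bigl\langle\rho\bigotimes_a\phi_a(L_ax),\bigotimes_b\phi_b(L_bx)\Bigr\rangle d\mu(x).
\end{equation}
The operator $\rho\colon\bigotimes_a\cH_a\to\bigotimes_b\cH_b$ is independent of the $\phi_i$ and intertwines the diagonal actions of $U$. Its norm is the product of the numbers \eqref{eq:vacuum} over $\tau\ne\tau_1$.

Let $w$ lie above $\tau\ne\tau_1$. By \eqref{eq:t}, the $|\tau(t_{ij})|$ are the squared absolute values of the entries of $\gamma$ in normalised bases. So they are at most $|\det\gamma^+|^2$, and $H_w\le|\det\gamma^+|^{4p}$. Above $\tau_1$ we have $H_w=1$. It follows that
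\begin{equation}\label{eq:rho}
\|\rho\|\le\prod_{w\mid\infty}H_w^{-r/(8p)}.
\end{equation}

Put $\tilde\phi_i=\sum_{u\in U}\omega(u)\phi_i$, a finite sum at almost every point. The function $f_i(x)=\|\tilde\phi_i(x)\|$ is $U$-invariant. Since $\gamma$ is connected, its stabiliser in $U^p\times U^p$ is the diagonal copy of $U$. Summing \eqref{eq:coefficient} and folding the integrals gives
\begin{align}
\sum_{\gamma'\in U^p\gamma U^p}\langle\omega(\gamma')\Phi_A,\Phi_B\rangle&=\int_{U\backslash Y^p}\Bigl\langle\rho\bigotimes_a\tilde\phi_a(L_ax),\bigotimes_b\tilde\phi_b(L_bx)\Bigr\rangle d\mu(x),\label{eq:fold}\\
\sum_{u\in U}\langle\omega(u)\phi_i,\phi_i\rangle&=\|f_i\|^2.\label{eq:fold1}
\end{align}

To justify these identities, put $f_i^+(x)=\sum_u\|\phi_i(ux)\|$. The integral $\int_Y\|\phi_i(ux)\|\,\|\phi_i(x)\|\,dx$ is at most a constant times $h(u)^{-r}$. So $\|f_i^+\|<\infty$ by Lemma~\ref{lem:height}, and then $\Lambda(f^+)<\infty$ by Prop.~\ref{prop:BL}. Thus Fubini's theorem applies.

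By \eqref{eq:rho} and Prop.~\ref{prop:BL}, the absolute value of \eqref{eq:fold} is at most
\[
\|\rho\|\,\Lambda(f)\le H^{Cp^2\log n-r/(8p)}\prod_i\|f_i\|\le H^{-r/(10p)}\prod_i\|f_i\|.
\]
Now let $S$ exhaust the finite places. By the absolute convergence in Prop.~\ref{prop:SW}, the left side of \eqref{eq:fold} tends to the sum over $T\gamma T$. By \eqref{eq:fold1} and \eqref{eq:norm}, $\|f_i\|$ tends to $\|\theta_{\alpha_i}(\phi_i)\|$.
\end{proof}

\subsection{The sum over all orbits}

\begin{lemma}\label{lem:count}
For $R\ge1$, there are at most $R^{Cp^2}$ classes of connected unitary matrices with $H\le R$.
\end{lemma}

\begin{proof}
By \eqref{eq:gap} we may assume that $R\ge2^{d/2}$. There are at most $2^{p^2}$ graphs. Fix one, with a spanning tree. Each class with this graph contains a matrix with $\gamma_{ba}=1$ on the edges of the tree.

To an edge of the tree attach the cycle weight $t_{ab}$. To any other edge attach the weight of the path which goes from $a$ to $b$ and returns through the tree. The latter weight is $\gamma_{ba}$ times a product of weights of the former kind. So these at most $p^2$ weights determine the class. Each has height at most $R$, and so takes at most $R^C$ values by Lemma~\ref{lem:height}.
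\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:connected}]
Fix a class. Consider the pairs $(\alpha,T\gamma T)$ with $\alpha\in\cA^I$ and with $\gamma\in\Isom(\alpha)$ in this class. We claim that such a pair is determined by any single coordinate $\alpha_i$.

By \eqref{eq:t}, the class determines $\alpha_j/\alpha_i$ modulo norms along each edge. So one coordinate determines $\alpha$. Suppose that $(\gamma_{ba})$ and $(y_b\gamma_{ba}y_a^{-1})$ both lie in $\Isom(\alpha)$. Then \eqref{eq:t} gives $\Nm y_a=\Nm y_b$ along each edge. After dividing all the $y_i$ by $y_1$, they lie in $E^1$. This proves the claim.

We have $\sum_{\alpha\in\cA}\|\theta_\alpha(\phi_{i,\alpha})\|^2=\|\theta_i\|^2$. By the claim, Prop.~\ref{prop:orbit} and the Cauchy--Schwarz inequality, the class contributes at most $H^{-r/(10p)}\prod\|\theta_i\|$ to $\kappa(I)$. Put $R_0=2^{d/2}$. By \eqref{eq:gap} and Lemma~\ref{lem:count}, the sum of $H^{-r/(10p)}$ over the classes is at most
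\[
\sum_{j\ge0}(2^{j+1}R_0)^{Cp^2}(2^jR_0)^{-r/(10p)}\le R_0^{-r/(20p)}=2^{-dr/(40p)}.\qedhere
\]
\end{proof}

\section{On Uniform Bounds for the Integrals}\label{sec:bounds}

It remains to prove Prop.~\ref{prop:BL}. We fix $\gamma$, the set $S$, and a spanning tree of the graph of $\gamma$. For $w\in S$, let $o_w$ be the sum of $|\ord_wt_{ij}|$ over the edges of the tree. When $w$ is understood, we write $q=q_w$.

\subsection{A local volume estimate}

For $\sigma\in\ZZ^I$ and an oriented edge $(i,j)$, put
\[
\delta_{ij}(\sigma)=\sigma_i-\sigma_j-r\ord_wg_{ij},\qquad\Delta_w(\sigma)=\max\bigl(0,\max_{(i,j)}\delta_{ij}(\sigma)\bigr).
\]
These are unchanged when a constant is added to $\sigma$. Let $\Sigma=\{\sigma\in\ZZ^I:\sigma_1=0\}$.

\begin{lemma}\label{lem:volume}
If $D_i\subset Y_w$ are measurable sets with $\vol D_i\le q^{\sigma_i}$, then
\[
\mu_w\{x\in Y_w^p:L_ix\in D_i\text{ for all }i\in I\}\le q^{\frac12\sum_i\sigma_i-\frac12\Delta_w(\sigma)}.
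\]
\end{lemma}

\begin{proof}
Suppose that the $p$ forms $L_i$ with $i\in J$ have determinant $D\ne0$. Keeping only the conditions for $i\in J$ bounds the measure by $|\det\gamma|_w^{r/2}|D|_w^{-r}\prod_{i\in J}q^{\sigma_i}$. Take $J$ to be
\[
A,\qquad B,\qquad(A\setminus\{a\})\cup\{b\},\qquad(B\setminus\{b\})\cup\{a\},
\]
where $ab$ is an edge. Up to sign, $D$ is respectively $1$, $\det\gamma$, $g_{ab}$ and $g_{ba}\det\gamma$. Put
\[
z=\tfrac12\Bigl(\sum_{i\in A}\sigma_i-\sum_{i\in B}\sigma_i-r\ord_w\det\gamma\Bigr).
\]
After division by $q^{\frac12\sum_i\sigma_i}$, the four bounds are $q^z$, $q^{-z}$, $q^{z-\delta_{ab}}$ and $q^{-z-\delta_{ba}}$. Geometric means of suitable pairs give $1$, $q^{-\delta_{ab}/2}$ and $q^{-\delta_{ba}/2}$.
\end{proof}

\begin{lemma}\label{lem:Delta}\leavevmode
\begin{enumerate}
\item For every $\sigma$ we have $q^{\Delta_w(\sigma)}\ge H_w^{r/(2p)}$.
\item For $k\ge0$, at most $(2k+1)^{2p}(1+r)^{o_w}$ elements $\sigma\in\Sigma$ satisfy $\Delta_w(\sigma)\le k$.
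\item If $o_w=0$, there is $\sigma^0\in\Sigma$ such that
\[
|(\sigma_i-\sigma_j)-(\sigma^0_i-\sigma^0_j)|\le2p\,\Delta_w(\sigma)
\]
for all $\sigma$ and all $i,j\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sum of the $\delta_{ij}$ along a closed path of weight $c$ is $r\log_q|c|_w$. This gives (1).

We have $\delta_{ij}+\delta_{ji}=-r\ord_wt_{ij}$. So if $\Delta_w(\sigma)\le k$, then $\delta_{ij}$ takes at most
\[
2k+1+r|\ord_wt_{ij}|\le(2k+1)(1+r)^{|\ord_wt_{ij}|}
\]
values. Its values on the tree determine $\sigma\in\Sigma$, and (2) follows.

For (3), choose $\sigma^0$ so that all the $\delta_{ij}(\sigma^0)$ vanish on the tree. On the tree we have $|\delta_{ij}(\sigma)|\le\Delta_w(\sigma)$. Now sum along the path from $i$ to $j$.
\end{proof}

\subsection{Removing one place}

We shall replace the spaces $Y_w$ one at a time by copies of $\ZZ$, which record only a scale. For $S'\subset S$, put
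\[
Y_{S'}=\prod_{w\in S'}Y_w\times\ZZ^{S\setminus S'},\qquad\Xi_{S'}=\prod_{w\in S'}Y_w^p\times\ZZ^{S\setminus S'},
\]
with counting measure on the factors $\ZZ$. An element $u\in U$ acts on the factor $\ZZ$ at $w$ by adding $-r\ord_wu$. We extend $L_i$ to a map $\Xi_{S'}\to Y_{S'}$ by the identity on these factors.

Call a measurable function $f\ge0$ on $Y_{S'}$ \emph{admissible} if
\[
f(uz)=\prod_{w\in S'}|u|_w^{-r/2}\cdot f(z)\qquad(u\in U).
\]
For admissible $f_i$, the densities in
\[
\|f_i\|^2=\int_{U\backslash Y_{S'}}f_i^2,\qquad\Lambda_{S'}(f)=\int_{U\backslash\Xi_{S'}}\prod_{i\in I}f_i(L_ix)\prod_{w\in S'}d\mu_w
\]
are $U$-invariant. Let $c(S')$ be the supremum of $\Lambda_{S'}(f)$ over admissible functions of norm one. Our task is to bound $c(S)$.

For $u\in U$ we have $\ord_wu=-\ord_{\bar w}u$. So $u$ is a root of unity as soon as its valuations vanish at all places of $S$ but one. Consequently, on each of the above spaces we may use a cut-off that does not depend on a prescribed coordinate $w$.

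Let $w\in S'$ and let the $f_i$ be admissible of norm one. We decompose each $f_i$ into level sets according to their volume, as in \cite[Lemma~5.1]{KT}. Write a point of $Y_{S'}$ as $(x,y)$ with $x\in Y_w$. For almost every $y$, the function $f_i(\cdot,y)$ lies in $L^2(Y_w)$. Let
\[
f_i^*(s,y)=\inf\{t\ge0:\vol\{x:f_i(x,y)>t\}\le s\}
\]
be its decreasing rearrangement, and put
\[
f_i'(k,y)=q^{k/2}f_i^*(q^k,y)\qquad(k\in\ZZ).
\]
Multiplication by $u$ scales volumes in $Y_w$ by $q^{-r\ord_wu}$. Hence $f_i'$ is admissible on $Y_{S'\setminus\{w\}}$. Moreover $f_i'(k,y)^2\le2\int_{q^{k-1}}^{q^k}f_i^*(s,y)^2\,ds$, so $\|f_i'\|^2\le2$.

At almost every point where $f_i>0$, there is a unique integer $k=\nu_{i,w}(x,y)$ with
\[
f_i^*(q^{k+1},y)<f_i(x,y)\le f_i^*(q^k,y).
\]
For fixed $y$, the set where $\nu_{i,w}=k$ has volume at most $q^{k+1}$. We also have
\begin{equation}\label{eq:nu}
\nu_{i,w}(uz)=\nu_{i,w}(z)-r\ord_wu.
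\end{equation}
At almost every $x\in\Xi_{S'}$ where the integrand of $\Lambda_{S'}(f)$ is non-zero, we define the $U$-invariant \emph{pattern}
\[
\sigma^w(x)=\bigl(\nu_{i,w}(L_ix)-\nu_{1,w}(L_1x)\bigr)_{i\in I}\in\Sigma.
\]

\begin{lemma}\label{lem:remove}
For $\sigma\in\Sigma$, the part of $\Lambda_{S'}(f)$ on which $\sigma^w=\sigma$ is at most
\[
(2q)^p\,q^{-\Delta_w(\sigma)/2}\,c(S'\setminus\{w\}).
\]
Hence $c(S')\le K_w\,c(S'\setminus\{w\})$, where
\[
K_w=(2q)^p\sum_{\sigma\in\Sigma}q^{-\Delta_w(\sigma)/2}<\infty.
\]
\end{lemma}

\begin{proof}
Use a cut-off that is independent of the coordinate $w$. Fix the other coordinates, and let $y_i$ be their image under $L_i$. Split the integral over $Y_w^p$ according to the value $k$ of $\nu_{1,w}$. By Lemma~\ref{lem:volume}, the part with pattern $\sigma$ is at most
\[
\sum_{k\in\ZZ}q^{-\Delta_w(\sigma)/2}\prod_{i\in I}q^{(k+\sigma_i+1)/2}f_i^*(q^{k+\sigma_i},y_i)=q^{p-\Delta_w(\sigma)/2}\sum_{k\in\ZZ}\prod_{i\in I}f_i'(k+\sigma_i,y_i).
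\]
The $2p$ translated functions $f_i'(\cdot+\sigma_i,\cdot)$ are admissible, of norm at most $\sqrt2$. Integrating over the other coordinates gives the bound. The finiteness of $K_w$ follows from Lemma~\ref{lem:Delta}(2).
\end{proof}

We can afford the factor $K_w$ only at the places that are accounted for by $H$. The remaining places must be treated together.

\subsection{The remaining places}

Put $i_0=1$ for $i\in A$ and $i_0=2p$ for $i\in B$.

\begin{lemma}\label{lem:window}
Let the $f_i$ be admissible of norm one on $Y_{S'}$. For $i\in I$ and $w\in S'$, let $J_{i,w}\subset\ZZ$ have diameter less than $r$. The part of $\Lambda_{S'}(f)$ on which
\[
\nu_{i,w}(L_ix)-\nu_{i_0,w}(L_{i_0}x)\in J_{i,w}\qquad\text{for all $i$ and $w$}
\]
is at most $N^{p-1}$. In particular $c(\emptyset)\le N^{p-1}$, and every $c(S')$ is finite.
\end{lemma}

\begin{proof}
Let $1_A$ and $1_B$ be the indicator functions of the conditions for $i\in A$ and for $i\in B$. By the Cauchy--Schwarz inequality, the square of the part in question is at most
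\[
\int_{U\backslash\Xi_{S'}}1_A\prod_{a\in A}f_a(L_ax)^2\,dx\ \cdot\int_{U\backslash\Xi_{S'}}1_B\prod_{b\in B}f_b(L_bx)^2\prod_{w\in S'}|\det\gamma|_w^r\,dx.
\]

In the first integral, take the points $z_a=L_ax\in Y_{S'}$ as variables. They are subject only to having the same integer coordinates. Use a cut-off that depends only on $z_1$. Fix $z_1$ and $a\ne1$, and let $D\subset Y_{S'}$ be the set of permitted $z_a$.

If $z$ and $uz$ both lie in $D$, then $\ord_wu=0$ for all $w\in S$. For $w\notin S'$ this holds because the integer coordinate is prescribed. For $w\in S'$ it follows from \eqref{eq:nu} and the bound on the diameter. So $\sum_u1_D(uz)\le N$, and $\int_Df_a^2\le N\|f_a\|^2=N$. Thus the first integral is at most $N^{p-1}$. The second is treated in the same way, with the variables $z_b=L_bx$.

For $S'=\emptyset$ there are no conditions, so $c(\emptyset)\le N^{p-1}$. The finiteness of all the $c(S')$ then follows from Lemma~\ref{lem:remove}.
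\end{proof}

\begin{lemma}\label{lem:entropy}
Let $S_0=\{w\in S:o_w=0\text{ and }H_w=1\}$. Then $c(S_0)\le2e^dN^{p-1}$.
\end{lemma}

\begin{proof}
Choose $S'\subset S_0$ so that $c=c(S')$ is as large as possible. We may assume that $c>0$. Choose admissible $f_i$ of norm one with $\Lambda_{S'}(f)\ge c/2$. Multiplying the integrand by a cut-off and dividing by $\Lambda_{S'}(f)$ gives a probability measure on $\Xi_{S'}$. For $w\in S'$, Lemma~\ref{lem:remove} and the maximality of $c$ give
\[
\Pr(\sigma^w=\sigma)\le2(2q)^pq^{-\Delta_w(\sigma)/2}.
\]

Call $\sigma$ \emph{far} if $\Delta_w(\sigma)\ge r/(4p)$. Define a random label $\ell_w$ to be $\sigma^w$ if this is far, and a fixed symbol $*$ otherwise. To bound its Shannon entropy, use $-t\log t\le\sqrt t$ for the far values and $-t\log t\le1-t$ for the value $*$. With Lemma~\ref{lem:Delta}(2), the entropy of $\ell_w$ is at most
\[
2\sum_{\sigma\text{ far}}\Pr(\sigma^w=\sigma)^{1/2}\le4(2q)^{p/2}\sum_{k\ge r/(4p)}(2k+1)^{2p}q^{-k/4}\le\sum_{k\ge r/(4p)}q^{-k/8}\le q^{-2}.
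\]
The last two steps hold for large $n$, uniformly in $q\ge2$, since $p\log n=o(r/p)$.

There are at most $2d$ places above each rational prime, so $\sum_wq_w^{-2}<d$. By subadditivity, the vector $(\ell_w)_{w\in S'}$ has entropy at most $d$. It therefore takes some value with probability at least $e^{-d}$.

On this event, each difference $\sigma^w_i-\sigma^w_j$ is confined to a set of diameter less than $r$. This is clear if $\ell_w$ is far, and follows from Lemma~\ref{lem:Delta}(3) if $\ell_w=*$. Lemma~\ref{lem:window} now gives $e^{-d}c/2\le N^{p-1}$, and $c(S_0)\le c$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Prop.~\ref{prop:BL}]
By Lemmas~\ref{lem:remove} and~\ref{lem:entropy},
\[
c(S)\le2e^dN^{p-1}\prod_{w\in S\setminus S_0}K_w.
\]
By \eqref{eq:gap} and $N\le8d^2$, we have $2e^dN^{p-1}\le H^{Cp}$.

In the sum defining $K_w$, write $q^{-\Delta_w/2}$ as the square of $q^{-\Delta_w/4}$. Bound one factor by Lemma~\ref{lem:Delta}(1) and sum the other using Lemma~\ref{lem:Delta}(2). This gives
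\[
K_w\le H_w^{-r/(8p)}(2q)^p(1+r)^{o_w}\sum_{k\ge0}(2k+1)^{2p}2^{-k/4}\le H_w^{-r/(8p)}q^{Cp(1+o_w)\log n},
\]
since the sum over $k$ is at most $(Cp)^{2p}$.

If $w\in S\setminus S_0$, then $o_w\ge1$ or $H_w\ge q$. In either case $q^{1+o_w}\le H_wq^{2o_w}$. Taking the product over the edges of the tree, we also have
\[
\prod_{w\in S}q_w^{o_w}\le\prod h(t_{ij})h(t_{ij}^{-1})=\prod h(t_{ij})^2\le H^{4p}.
\]
Hence $\prod_{w\in S\setminus S_0}q_w^{1+o_w}\le H^{1+8p}$. As $H_w=1$ for $w\in S_0$, we conclude that
\[
c(S)\le H^{Cp^2\log n}\prod_{w\in S}H_w^{-r/(8p)}.\qedhere
\]
\end{proof}

\begin{thebibliography}{MVW87}

\bibitem[ABL18]{ABL} M.~Ab\'ert, N.~Bergeron and E.~Le~Masson, \emph{Eigenfunctions and random waves in the Benjamini--Schramm limit}, arXiv:1810.05601.

\bibitem[BL76]{BL} H.~J.~Brascamp and E.~H.~Lieb, \emph{Best constants in Young's inequality, its converse, and its generalization to more than three functions}, Adv. Math. 20 (1976), 151--173.

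\bibitem[BMM16]{BMM} N.~Bergeron, J.~Millson and C.~M\oe glin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016), 1--125.

\bibitem[Cat91]{Ca} F.~Catanese, \emph{Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations}, Invent. Math. 104 (1991), 263--289.

\bibitem[CD05]{CD} Z.~Chen and J.~Dongarra, \emph{Condition numbers of Gaussian random matrices}, SIAM J. Matrix Anal. Appl. 27 (2005), 603--620.

\bibitem[Clo92]{Cl} L.~Clozel, \emph{Produits dans la cohomologie holomorphe des vari\'et\'es de Shimura}, J. Reine Angew. Math. 430 (1992), 69--83.

\bibitem[Der11]{De} M.~Deraux, \emph{Forgetful maps between Deligne--Mostow ball quotients}, Geom. Dedicata 150 (2011), 377--389.

\bibitem[Eys18]{Ey} P.~Eyssidieux, \emph{Orbifold K\"ahler groups related to arithmetic complex hyperbolic lattices}, arXiv:1805.00767.

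\bibitem[HK20]{HK} P.~Humphries and R.~Khan, \emph{On the random wave conjecture for dihedral Maa\ss\ forms}, Geom. Funct. Anal. 30 (2020), 34--125.

\bibitem[HS93]{HS} G.~H\"ohn and N.-P.~Skoruppa, \emph{Un r\'esultat de Schinzel}, J. Th\'eor. Nombres Bordeaux 5 (1993), 185.

\bibitem[Ich07]{Ic} A.~Ichino, \emph{On the Siegel--Weil formula for unitary groups}, Math. Z. 255 (2007), 721--729.

\bibitem[Kaz77]{Ka} D.~Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. 32 (1977), 235--248.

\bibitem[KT98]{KT} M.~Keel and T.~Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998), 955--980.

\bibitem[Li92]{Li} J.-S.~Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. 428 (1992), 177--217.

\bibitem[Liu21]{Liu} Y.~Liu, \emph{Fourier--Jacobi cycles and arithmetic relative trace formula}, with an appendix by C.~Li and Y.~Zhu, Camb. J. Math. 9 (2021), 1--147.

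\bibitem[Liv81]{Liv} R.~Livn\'e, \emph{On certain covers of the universal elliptic curve}, Ph.D. thesis, Harvard University, 1981.

\bibitem[LM04]{LM} T.~Loher and D.~Masser, \emph{Uniformly counting points of bounded height}, Acta Arith. 113 (2004), 277--297.

\bibitem[LP24]{LP} C.~Llosa~Isenrich and P.~Py, \emph{Subgroups of hyperbolic groups, finiteness properties and complex hyperbolic lattices}, Invent. Math. 235 (2024), 233--254.

\bibitem[M\'in08]{Mi} A.~M\'inguez, \emph{Correspondance de Howe explicite: paires duales de type II}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) 41 (2008), 717--741.

\bibitem[MVW87]{MVW} C.~M\oe glin, M.-F.~Vign\'eras and J.-L.~Waldspurger, \emph{Correspondances de Howe sur un corps $p$-adique}, Lecture Notes in Math. 1291, Springer, 1987.

\bibitem[Sch73]{Sc} A.~Schinzel, \emph{On the product of the conjugates outside the unit circle of an algebraic number}, Acta Arith. 24 (1973), 385--399.

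\bibitem[SZ15]{SZ} B.~Sun and C.-B.~Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015), 939--983.

\bibitem[Ven01]{Ve} T.~N.~Venkataramana, \emph{Cohomology of compact locally symmetric spaces}, Compositio Math. 125 (2001), 221--253.

\bibitem[Wei65]{We} A.~Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. 113 (1965), 1--87.

\end{thebibliography}

\end{document}
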